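\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Nm}{\operatorname{N}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Six-point clusters and abelian surfaces]%
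      {Reduction of six-point clusters and the number \\
       of abelian surfaces of bounded Faltings height}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

In this paper, we use the reduction theory of clusters of six points
in~$\BP^1$ to count principally polarised abelian surfaces over~$\Q$
by Faltings height. It turns out that almost none of them are Jacobians.

The reduction theory of \cite{StollCremona} and~\cite{Stoll} attaches a
positive definite quadratic form to a point cluster and chooses coordinates
in which this form is reduced. Its purpose is to find small equations.
This raises a quantitative question: can such equations be controlled
well enough, in terms of an \emph{intrinsic} size, to count the varieties
they define? For abelian varieties the intrinsic size is the Faltings
height~$h$ of~\cite{Faltings}. We take it over~$\Q$ (it is not the stable
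height) and put $H = e^h$. In dimension one, Hortsch~\cite{Hortsch} proved that
\begin{equation} \label{E:Hortsch}
  \#\{E/\Q : H(E) \le X\} = \kappa X^{10} + O\bigl(X^6 (\log X)^3\bigr)\,,
\end{equation}
where $\kappa > 0$ is given by an explicit integral. We settle the next
dimension. All objects are counted up to isomorphism over~$\Q$.

\begin{Theorem} \label{T:main}
  The number of principally polarised abelian surfaces $A/\Q$ with
  $H(A) \le X$ is
  \[ 5 \kappa^2 X^{10} \log X + O(X^{10})\,. \]
  The main term comes from products of two elliptic curves over~$\Q$.
  Weil restrictions of elliptic curves over quadratic fields contribute
  $\asymp X^{10}$, and all other surfaces contribute $O(X^{9.84})$.
\end{Theorem}

So although the moduli space is unirational, almost all surfaces
over~$\Q$ lie on one divisor in it. The substance of the theorem is the
following bound, in which $H(C)$ is the height of the Jacobian of~$C$.

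\begin{Theorem} \label{T:curves}
  For every $\eps > 0$, the number of curves $C/\Q$ of genus~$2$ with
  $H(C) \le X$ is $O_\eps(X^{305/31 + \eps})$.
\end{Theorem}

As far as we know, Theorem~\ref{T:main} is the first asymptotic count of
all principally polarised abelian varieties of a given dimension greater
than one over a number field. Besides~\eqref{E:Hortsch}, the closest earlier
results count certain hyperelliptic curves and abelian surfaces over
function fields by discriminant~\cite{HanPark}, or families of curves of
genus~$2$ over~$\Q$ by naive height, see for example~\cite{LR}.
The relation between the Faltings height and heights on stacks is
discussed in \cite[\S~3.4]{ESZB}.

The difficulty is absent in dimension one, where the Faltings height and
the naive height agree up to logarithms. A curve of genus~$2$ can
degenerate while its Jacobian does not. This happens when the six branch
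points fall into two tight triples, and then the coefficients of the curve
can exceed its Faltings height by a power of that height.

Our approach is as follows. We take the period form of~$C$ as the
covariant of its branch cluster and reduce the N\'eron lattice with respect
to it. This gives a sextic form~$F$ and a number $T \ge 1$, which measures
the excess size of~$F$ over all places. The key local fact
(Corollary~\ref{C:quadratic}) is that, wherever $F$ is large, a single
quadratic polynomial is small at all six roots. It has two consequences.
First, the discriminant~$D$ of the algebra of roots satisfies
$|D| T^2 \ll X^{10+\eps}$. Second, the curves with excess about~$T$ fall
into roughly $T^3$ classes, and two forms in the same class have a small
resultant. When $|D|$ is large, this bounds the number of curves. When
$|D|$ is small, we count sextic fields instead. Schmidt's
bound~\cite{Schmidt} for the number of these fields would give exactly
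the exponent~$10$, which is not enough. We need its improvement by
Bhargava, Shankar and Wang~\cite{BSW}.

Several ingredients are adapted from elsewhere. Discriminants and
integral differentials of hyperelliptic curves are compared in
\cite{Liu} and~\cite{Kausz}. Separating polynomials by their resultant
is a standard device in metric number theory~\cite{Sprindzuk}. The use of
cross ratios and unit equations in Lemma~\ref{L:algebra} goes back
to~\cite{BM}; compare also~\cite{BEG}.

\section{Basics}

Throughout, $X \ge 3$. For a place~$v$ of~$\Q$, we extend the usual absolute
value $|\cdot|_v$ to~$\bar\Q_v$, and we write $\|\cdot\|_v$ for the maximum
norm of a vector, or of the coefficients of a form. Implied constants
depend at most on~$\eps$; in particular, they do not depend on~$v$. A product
of absolute constants over the primes dividing an integer $n \le X^{O(1)}$
is $\ll X^\eps$.

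For an abelian variety~$A/\Q$, the number $H(A)^{-2}$ is the volume
of~$A(\C)$ with respect to a generator of the top exterior power of the
N\'eron lattice of invariant differentials. This is the normalisation
of~\cite{Hortsch}, where $H^{12}$ is denoted~$H_F$.

Let $C/\Q$ be a curve of genus~$2$, and let $\Lambda \subset H^0(C, \Omega^1)$
be the N\'eron lattice of its Jacobian. The period form
$\|\omega\|^2 = \frac{i}{2} \int_{C(\C)} \omega \wedge \bar\omega$
is the Hermitian extension of a Euclidean norm on $\Lambda \otimes \R$,
and $\Lambda$ has covolume $H(C)^{-1}$.

A basis $(\omega_1, \omega_0)$ of the differentials gives functions
$x = \omega_1/\omega_0$ and $y = dx/\omega_0$. They satisfy $y^2 = F(x,1)$
for a binary sextic~$F$ with discriminant $\Delta(F) \neq 0$, and
$(\omega_1, \omega_0) = (x\,dx/y,\, dx/y)$. We have
$F(\omega_1, \omega_0) = (\omega_0^2\,dx)^2$. If the basis, written as a
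column, is multiplied by a matrix~$\gamma$, then $\omega_0^2\,dx$ is
multiplied by $\det \gamma$. The new form $F^\gamma$ therefore satisfies
\begin{equation} \label{E:transform}
  F^\gamma(\gamma \xi) = (\det \gamma)^2 F(\xi)\,, \qquad
  \Delta(F^\gamma) = (\det \gamma)^{-10} \Delta(F)\,.
\end{equation}

\begin{Definition}
  For each curve~$C$, fix a reduced basis of~$\Lambda$, so that
  $\|\omega_0\| \le \|\omega_1\|$ and
  $|\langle \omega_0, \omega_1 \rangle| \le \frac12 \|\omega_0\|^2$.
  The associated sextic~$F$ is the \emph{reduced form} of~$C$. Let
  $\lambda_i \in 2^\Z$ satisfy $\lambda_i \le \|\omega_i\| < 2\lambda_i$. Put
  $\gamma_\infty = \operatorname{diag}(\lambda_1^{-1}, \lambda_0^{-1})$,
  put $\gamma_p = 1$ for primes~$p$, and let $F_v = F^{\gamma_v}$.

  Let $\mu_p = \max\{1, \|F\|_p\}$, and let $\mu_\infty$ be the least power
  of~$2$ that is at least $\max\{1, \|F_\infty\|_\infty\}$. Finally, set
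  \[ q = \prod_p \mu_p\,, \qquad T = q \mu_\infty\,, \qquad
     c_v = \frac{\mu_v}{\|F_v\|_v}\,, \qquad c = \prod_v c_v\,. \]
\end{Definition}

The form $F$ determines~$C$, and $q$ is its denominator. We have
$\lambda_0 \lambda_1 \asymp H(C)^{-1}$ and $c_v \ge 1$. If $\mu_p > 1$,
then $c_p = 1$, and if $\mu_\infty > 1$, then $c_\infty < 2$.
We write $\mathcal A$ for the \'etale algebra of the cluster
$\{F = 0\} \subset \BP^1$ and $D$ for its discriminant. Then
$\Delta(F) = D r^2$ with $r \in \Q_{>0}$.

We will use the following known results.
\begin{itemize}
  \item[(a)] The number of fields of degree at most~$5$ with
        $|D| \le Y$ is $\ll Y$, see \cite{DH, Bhargava4, Bhargava5}.
        Hence the number of sextic \'etale algebras with $|D| \le Y$ that
        are not fields is $\ll Y^{1+\eps}$.
  \item[(b)] The number of sextic fields with $|D| \le Y$ is
        $\ll Y^{61/32+\eps}$, see \cite[Theorem~2]{BSW}.
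  \item[(c)] In a number field of degree~$d$, the equation $u + u' = 1$
        has at most $3 \cdot 7^{d + 2s}$ solutions in $S$-units, where
        $S$ consists of $s$ places and includes the infinite
        ones~\cite{Evertse}.
\end{itemize}

\begin{Lemma} \label{L:box}
  Let $K$ be a number field of degree $n \le 6$, and let $\fc$ be a
  fractional ideal. For the embeddings $\sigma \colon K \to \C$, let
  $R_\sigma = R_{\bar\sigma} > 0$, and put $B = \prod_\sigma R_\sigma/\Nm\fc$. Then
  \[ \#\{z \in \fc : |\sigma z| \le R_\sigma \text{ for all } \sigma\}
       \ll 1 + B^{(n-1)/n} + B\,|D_K|^{-1/2}\,. \]
  In particular, any translate of this box contains $\ll 1 + B$ points of~$\fc$.
\end{Lemma}
\begin{proof}
  Let $\nu_1 \le \dots \le \nu_n$ be the successive minima of the box.
  The number of points is $\ll \prod_i \max\{1, \nu_i^{-1}\}$,
  see~\cite{BHW}. If $\nu_n \le 1$, this is $\ll B |D_K|^{-1/2}$ by
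  Minkowski's second theorem. Otherwise it is $\ll 1 + \nu_1^{-(n-1)}$.
  A nonzero element of~$\fc$ has absolute norm at least $\Nm\fc$, so
  $\nu_1^n B \ge 1$. For translates, take differences.
\end{proof}

\section{The Cluster at One Place}

In this section we fix $v$ and drop it from the absolute values. We first
move the roots of~$F_v$ away from infinity. For a root $(x : z)$ with
$\max\{|x|, |z|\} = 1$, the value $|x - jz|$ is smaller than a suitable absolute
constant for at most one $j \in \{0, \dots, 6\}$. So there is a~$j$ for which
all six values are $\gg 1$. Fix such a~$j$, called the \emph{chart} at~$v$,
and apply the further change of basis $(x, z) \mapsto (z, x - jz)$.
The curve becomes
\[ y^2 = f(x) = a \prod_{i=1}^6 (x - \alpha_i)\,, \qquad
   |\alpha_i| \ll 1\,, \qquad |a| \asymp \|F_v\|_v\,. \]
If $v = p$, then $x\,dx/y$ and $dx/y$ form a basis of $\Lambda \otimes \Z_p$.
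If $v = \infty$, then $\|(u_1 x + u_0)\,dx/y\| \asymp \max\{|u_0|, |u_1|\}$
for $u_0, u_1 \in \C$. We set
\[ L_p = 1\,, \qquad
   L_\infty = \log\Bigl(2 + \max_{i \neq k} |\alpha_i - \alpha_k|^{-1}\Bigr)\,. \]
All later estimates rest on the next lemma.

\begin{Lemma} \label{L:three}
  Take any three roots of~$f$, and let $\rho$ be the smallest and $\delta$ the
  largest of their mutual distances. Then $|a| \rho \delta \ll L_v$.
\end{Lemma}
\begin{proof}
  Call the three roots $\alpha_1, \alpha_2, \alpha_3$, and label the others
  $\beta_1, \beta_2, \beta_3$ so that $\beta_1, \beta_2$ is a closest pair
  among them. Consider
  \[ \omega = \frac{(x - \beta_1)\,dx}{y}\,, \quad
     \eta_1 = \frac{dx}{\prod_{i \le 3}(x - \alpha_i)}\,, \quad
     \eta_2 = \frac{(x - \beta_1)\,dx}{(x - \beta_2)(x - \beta_3)}\,. \]
  Then $\omega^{\otimes 2} = a^{-1} \eta_1 \eta_2$. Partial fractions give
  \[ \eta_1 = \sum_{i=1}^3 s_i \frac{dx}{x - \alpha_i}\,, \qquad
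     \eta_2 = \sum_{k=2}^3 t_k \frac{dx}{x - \beta_k}\,. \]
  By the triangle inequality, $|s_i| \le 2/(\rho\delta)$ and $|t_k| \le 2$.
  For $v = p$, these bounds hold without the factors~$2$.

  Let $v = \infty$. Then $1 \ll \|\omega\|^2 = 2 |a|^{-1} \int_\C |\eta_1| |\eta_2|$.
  Take a disc around~$0$ of bounded radius that contains all the roots in its
  inner half. Over this disc, the integral of
  $|x - \alpha_i|^{-1} |x - \beta_k|^{-1}$ with respect to area is $\ll L_\infty$.
  Outside it, the density of $|\eta_1| |\eta_2|$ is $\ll |x|^{-4}$.
  Since $\rho\delta \ll 1$, we obtain $1 \ll L_\infty/(|a| \rho \delta)$.

  Let $v = p$. Choose a finite extension of~$\Q_p$, with ring of integers~$\CO$,
  that contains the roots and an element~$b$ with $|b|^2 = |a| \rho \delta$,
  and over which $C$ has a regular semistable model~$\CC$. Let $\Gamma$ be a
  component of the special fibre. It has multiplicity one, so any nonzero
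  rational function~$u$ is a constant times a function that is a unit at the
  generic point of~$\Gamma$. Hence $du/u$ is regular at that point.
  The bounds on $s_i$ and~$t_k$ now show that $(b\omega)^{\otimes 2}$, and
  therefore $b\omega$, is regular at the generic point of every~$\Gamma$.
  As $\omega$ is holomorphic on~$C$, it follows that
  $b\omega \in H^0(\CC, \omega_{\CC/\CO})$.

  This module is the N\'eron lattice over~$\CO$, because $\operatorname{Pic}^0_{\CC/\CO}$
  is the identity component of the N\'eron model \cite[\S~9.5]{BLR}. The N\'eron
  mapping property gives a morphism from the base change of the N\'eron model
  over~$\Z_p$ to the N\'eron model over~$\CO$. Pulling back differentials, we find
  $b\omega \in \Lambda \otimes \CO$. The coefficient of $x\,dx/y$ in~$b\omega$
  is~$b$, so $|b| \le 1$.
\end{proof}

\begin{Corollary} \label{C:quadratic}
  If $\mu_v > 1$, then there is a monic quadratic polynomial $Q \in \Q_v[x]$
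  with coefficients of absolute value $\ll 1$ such that
  \[ |Q(\alpha_i)| \ll L_v/\mu_v \qquad (1 \le i \le 6)\,. \]
\end{Corollary}
\begin{proof}
  Let $\alpha_1, \alpha_2$ be two roots at maximal distance, and put
  $Q_0 = (x - \alpha_1)(x - \alpha_2)$. For $i \ge 3$, Lemma~\ref{L:three}
  applied to $\alpha_1, \alpha_2, \alpha_i$ gives
  $|Q_0(\alpha_i)| \le \rho\delta \ll L_v/\mu_v$. The Galois group of~$f$
  over~$\Q_v$ permutes the roots and preserves absolute values, so the
  conjugates of~$Q_0$ satisfy the same bounds. Let $Q$ be their average over
  this group, whose order is at most~$720$.
\end{proof}

\begin{Example}
  Let $p \ge 5$ and consider $y^2 = p^{-1}(x^3 - p^3)(1 - p^3 x^3)$.
  The substitutions $x = pu$ and $x = 1/(pu)$ show that the stable reduction
  at~$p$ consists of two copies of the elliptic curve $w^2 = u^3 - 1$.
  Each of $dx/y$ and $x\,dx/y$ reduces to a nonzero differential on one copy and
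  to zero on the other. So they form a basis of $\Lambda \otimes \Z_p$, and
  $\mu_p = p$. Here $D$ is prime to~$p$ and $\Delta(F)$ has valuation~$2$.
  This shows that the power of~$q$ in part~(1) of the next proposition
  cannot be increased.
\end{Example}

\section{Reduced Forms of Bounded Height}

From now on, all curves satisfy $H(C) \le X$.

\begin{Proposition} \label{P:disc}
  There is an absolute constant $N \in \Z_{>0}$ such that the following hold.
  \begin{enumerate}
    \item $Nr/q$ is an integer.
    \item $H(C) \gg 1$, and if $\mu_\infty > 1$, then $L_\infty \ll \log X$.
    \item $|D| r^2 \ll X^{10+\eps}$ and $|D|\,T^2 c^{10} \ll X^{10+\eps}$.
  \end{enumerate}
\end{Proposition}
\begin{proof}
  Suppose $\mu_v > 1$, and let $Q$ be as in Corollary~\ref{C:quadratic}.
  The polynomials $1$, $x$, $Q$, $xQ$, $Q^2$, $xQ^2$ are monic of degrees
  $0, \dots, 5$. So the determinant of their values at the~$\alpha_i$ is the
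  Vandermonde determinant~$V$ of the roots. Note that
  $|\Delta(F_v)|_v \asymp \mu_v^{10} |V|_v^2$.

  (1) Let $p \mid q$, and let $\alpha$ be the class of~$x$ in
  $\Q_p[x]/(f) = \mathcal A \otimes \Q_p$. All conjugates of the elements
  \[ 1\,, \quad \alpha\,, \quad Q(\alpha)/q\,, \quad \alpha Q(\alpha)/q\,, \quad
     Q(\alpha)^2/q^2\,, \quad \alpha Q(\alpha)^2/q^2 \]
  have absolute value $\ll 1$. Their valuations lie in $\frac{1}{60}\Z$, so these
  elements are integral for large~$p$, and in any case after multiplication
  by a fixed integer. Their discriminant is $V^2/q^{12}$. Hence
  $|V|_p^2 \ll \mu_p^{-12} |D|_p$, which gives $|r/q|_p \ll 1$.

  If $p \nmid q$, then $F/c_p$ is $p$-integral, so its discriminant is that of an
  order in $\mathcal A \otimes \Q_p$, see~\cite{BM}. Thus $r/c_p^5 \in \Z_p$.
  Put $c_0 = \prod_p c_p$. We have shown that $Nr/(q c_0^5) \in \Z$ for an
  absolute constant~$N$. This proves (1), and also
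  \begin{equation} \label{E:finite}
    |\Delta(F)| \gg |D|\,q^2 c_0^{10} \ge 1\,.
  \end{equation}

  (2) and (3) Write $H = H(C)$. By~\eqref{E:transform}, we have
  $|\Delta(F)| \asymp H^{10} |\Delta(F_\infty)|$. If $\mu_\infty = 1$, then
  $|\Delta(F_\infty)| \ll c_\infty^{-10}$, and the claims follow
  from~\eqref{E:finite}.

  Let $\mu_\infty > 1$. For $i \neq k$ we have
  $H^{-10} \ll |\Delta(F_\infty)| \ll \mu_\infty^{10} |\alpha_i - \alpha_k|^2$,
  so $L_\infty \ll \log(2 + H\mu_\infty)$. Estimating the determinant column by
  column gives $|V| \ll (L_\infty/\mu_\infty)^6$. Therefore
  \[ |\Delta(F)|\,\mu_\infty^2 \ll H^{10} \bigl(\log(2 + H\mu_\infty)\bigr)^{12}\,. \]
  Since $|\Delta(F)| \gg 1$, this implies $H \gg 1$ and $\mu_\infty \ll X^6$, which
  gives~(2). Now (3) follows from~\eqref{E:finite} and $c_\infty < 2$.
\end{proof}

We call $(\lambda_0, \lambda_1, \mu_\infty, q)$ the \emph{type} of~$C$.
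The following lemma is the bound one gets from the size of the
coefficients alone.

\begin{Lemma} \label{L:naive}
  Let $T_0 \ge 1$. The curves with $T \le T_0$ have $\ll X^\eps T_0$ different
  types, and there are $\ll X^{15/2+\eps}\,T_0^{17/2}$ such curves.
\end{Lemma}
\begin{proof}
  Write $F = \sum_j a_j x^{6-j} z^j$, and put $s = \lambda_1/\lambda_0 \ge 1$ and
  $U = T/(\lambda_0\lambda_1) \ll TX$. The inequality
  $\|F_\infty\|_\infty \le \mu_\infty$ says that the integers $q a_j$ satisfy
  $|q a_j| \le U s^{j-3}$. As $\Delta(F) \neq 0$, one of $a_0, a_1$ is nonzero.
  Hence $s^2 \le U$.

  By Proposition~\ref{P:disc}, the numbers $\lambda_0 \lambda_1$, $s$
  and~$\mu_\infty$ lie between $X^{-O(1)}$ and~$X^{O(1)}$. They are powers of~$2$,
  and $q \le T_0$. This bounds the number of types. For a given type,
  $U s^{j-3} \ge 1$ when $j \ge 1$, so the number of forms is
  \[ \ll (1 + U s^{-3}) \prod_{j=1}^6 U s^{j-3} = U^7 + U^6 s^3 \ll U^{15/2}\,.
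     \qedhere \]
\end{proof}

\begin{Lemma} \label{L:algebra}
  The number of curves with a given algebra~$\mathcal A$ is
  $\ll X^{5+\eps} |D|^{-1/2}$.
\end{Lemma}
\begin{proof}
  By Proposition~\ref{P:disc}, there are $\ll X^{5+\eps} |D|^{-1/2}$ possible values
  of the positive integer~$Nr$. Fix one of them, and let $S$ be the set of
  primes dividing $N \cdot Nr \cdot D$. For $p \notin S$, the form~$F$ is
  $p$-integral with unit discriminant, because $q \mid Nr$.

  Let $M$ be the splitting field of~$\mathcal A$. Index the roots of~$F$ by
  $\Hom(\mathcal A, M)$, compatibly with the Galois action. The roots remain
  distinct at all places outside~$S$, so each of their cross ratios~$u$ is such that $u$
  and $1 - u$ are $S$-units in~$M$. By~(c), there are
  $e^{O(\#S + 1)} \ll X^\eps$ possible systems of cross ratios.

  Suppose $F$ and~$G$ give the same system. The unique element of $\PGL(2, M)$
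  that matches their indexed roots is Galois invariant. Represent it by a
  primitive integral matrix~$\gamma$, so that $G = t \cdot (F \circ \gamma)$ with
  $t \in \Q^\times$. For $p \notin S$, the matrix~$\gamma$ maps three points that are
  distinct modulo~$p$ to three such points. So it is invertible over~$\Z_p$,
  and $t$ is a unit at~$p$. The curve $y^2 = G(x,1)$ is the twist of
  $y^2 = F(x,1)$ by~$t$, and there are at most $2^{\#S+1} \ll X^\eps$ such twists.
\end{proof}

We now sort the curves according to their quadratic polynomials. Put
$e_p = 1/\mu_p$ and $e_\infty = (\log X)/\mu_\infty$, and suppose that $\mu_v > 1$.
We can round the coefficients of~$Q$ to within~$1/\mu_v$. So we may assume that $Q$
belongs to a set of $\ll \mu_v^2$ polynomials that depends only on $v$ and~$\mu_v$,
and still have $|Q(\alpha_i)| \ll e_v$ for all~$i$. For each polynomial in this set, fix
an ordering $\beta, \beta'$ of its roots. Let $k$ be the number of~$i$ with
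$|\alpha_i - \beta| \le |\alpha_i - \beta'|$.

\begin{Definition}
  Two curves are in the same \emph{class} if they have the same type and,
  at each place with $\mu_v > 1$, the same chart, the same~$Q$ and the same~$k$.
\end{Definition}

A type splits into $\ll X^\eps T^2$ classes. By Lemma~\ref{L:naive},
\begin{equation} \label{E:classes}
  \text{the curves with $T \le T_0$ fall into $\ll X^\eps T_0^3$ classes.}
\end{equation}

\begin{Proposition} \label{P:class}
  Suppose that a class contains a curve whose reduced form~$F$ is irreducible,
  with invariants $D$, $T$ and~$c$. Then the number of curves in the class is
  \[ \ll X^\eps \bigl(c + X^{10}\,T^{-5} + X^{12}\,T^{-6}\,|D|^{-1/2}\bigr)\,. \]
\end{Proposition}
\begin{proof}
  Let $\mathcal G$ be the finite set of reduced forms in the class. Let $\theta$ be a
  root of $F(x,1)$, and put $K = \Q(\theta)$. We will count the values
  $G(\theta, 1) \in K$ for $G \in \mathcal G$.

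  We begin with a place where $\mu_v > 1$. Put
  \[ \delta = \max\{|\beta - \beta'|, e_v^{1/2}\}\,, \qquad \rho = e_v/\delta \le \delta\,. \]
  Suppose that $|Q(\alpha)| \ll e_v$ and $|\alpha - \beta| \le |\alpha - \beta'|$.
  Then $|\alpha - \beta|^2$ and $|\alpha - \beta| |\beta - \beta'|$ are both
  $\ll e_v$, so $|\alpha - \beta| \ll \rho$. The same holds with $\beta$ and~$\beta'$
  exchanged. In the common chart, every form in~$\mathcal G$ therefore has $k$
  roots within $O(\rho)$ of~$\beta$, and its other roots lie within $O(\rho)$
  of~$\beta'$.

  Let $g$ be the polynomial of $G \in \mathcal G$ in this chart. At the first
  $k$ roots~$\alpha_i$ of~$f$ we get $|g(\alpha_i)| \ll \mu_v \rho^k \delta^{6-k}$,
  and at the others $|g(\alpha_i)| \ll \mu_v \rho^{6-k} \delta^k$. Since
  $k^2 + (6-k)^2 \ge 18$ and $\rho \le \delta$,
  \[ \prod_{i=1}^6 \max_{G} |g(\alpha_i)|
       \ll \mu_v^6\,\rho^{k^2 + (6-k)^2}\,\delta^{2k(6-k)}
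       \le \mu_v^6\,e_v^{18}\,. \]

  For any place~$v$ and any embedding $\sigma \colon K \to \bar\Q_v$, let $\xi_\sigma$
  be the image of the vector $(\sigma\theta, 1)$ under~$\gamma_v$. We have
  \begin{equation} \label{E:local}
    \prod_\sigma \max_G |G_v(\xi_\sigma)|_v
      \le C_v\,\mu_v^{-12} \prod_\sigma \|\xi_\sigma\|_v^6\,,
  \end{equation}
  where $C_\infty \ll (\log X)^{18}$, $C_p \ll 1$ for $p \mid q$, and $C_p = 1$ otherwise.
  For $\mu_v > 1$ this is what we have just proved, and for $\mu_v = 1$ it follows
  from $\|G_v\|_v \le 1$.

  Let $a_0 \neq 0$ be the leading coefficient of~$F$. By~\eqref{E:transform},
  \[ G_v(\xi_\sigma) = (\det \gamma_v)^2\,G(\sigma\theta, 1)\,, \qquad
     F_v(\xi) = a_0 (\det \gamma_v)^{-4} \prod_\sigma \det(\xi, \xi_\sigma)\,. \]
  The second formula gives
  $\prod_\sigma \|\xi_\sigma\|_v \asymp |a_0|_v^{-1} |\det \gamma_v|_v^4 \|F_v\|_v$,
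  with equality at finite places. We insert this into~\eqref{E:local} and multiply
  over all~$v$. Using the product formula for~$a_0$, together with
  $|\det \gamma_\infty| \ll X$ and $\prod_v \|F_v\|_v = T/c$, we obtain
  \[ B := \prod_v \prod_\sigma \max_G |G(\sigma\theta, 1)|_v
       \ll X^{12+\eps}\,T^{-6}\,c^{-6}\,. \]

  If the values $G(\theta, 1)$ are not all zero, apply Lemma~\ref{L:box} to the
  ideal they generate, with $R_\sigma = \max_G |G(\sigma\theta, 1)|$. In either case,
  the number of values is $\ll 1 + B^{5/6} + B |D|^{-1/2}$. Two forms with the same
  value differ by~$tF$ for some $t \in \Q$. Here $|t|_p \le c_p$ for all~$p$ and
  $|t|_\infty \le 2 c_\infty$, which leaves $\ll c$ possibilities. Hence
  $\#\mathcal G \ll c\,(1 + B^{5/6} + B |D|^{-1/2})$, and the claim follows
  since $c \ge 1$.
\end{proof}

\section{Counting Curves of Genus Two}

\begin{proof}[Proof of Theorem~\ref{T:curves}]
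  Put $Y = X^{320/93}$. We divide the curves into four sets.

  (1) $T \le X^{1/4}$. By Lemma~\ref{L:naive}, there are $\ll X^{77/8+\eps}$ such curves.

  (2) $T > X^{1/4}$ and $F$ is reducible. Then $|D| \ll X^{19/2+\eps}$ by
  Proposition~\ref{P:disc}. Lemma~\ref{L:algebra}, (a) and partial summation
  bound the number of curves by $\ll X^{5 + 19/4 + \eps} = X^{39/4+\eps}$.

  (3) $F$ is irreducible and $|D| \le Y$. Lemma~\ref{L:algebra} and~(b) give the bound
  \[ \ll X^{5+\eps}\,Y^{61/32 - 1/2} = X^{305/31+\eps}\,. \]

  (4) $T > X^{1/4}$, $F$ is irreducible and $|D| > Y$. We split this set into
  $\ll \log X$ ranges $T_0/2 < T \le T_0$. By Proposition~\ref{P:disc}, each curve
  in such a range satisfies $T_0^3\,c \ll X^{15+\eps}\,Y^{-3/2}$.
  By~\eqref{E:classes} and Proposition~\ref{P:class}, the number of curves in the
  range is
  \[ \ll X^\eps \bigl(X^{15}\,Y^{-3/2} + X^{10}\,T_0^{-2}
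                       + X^{12}\,T_0^{-3}\,Y^{-1/2}\bigr)\,. \]
  The three terms are at most $X^{305/31}$, $X^{19/2}$ and $X^{9.53}$, respectively.

  The largest exponent that occurs is $305/31 = 9.838\ldots$
\end{proof}

\begin{Remark}
  We do not determine the order of growth for curves of genus~$2$. The number
  of integral sextics with coefficients of size~$X$ suggests that it is~$X^7$,
  but this is only a heuristic. The bottleneck lies in cases (3) and~(4):
  a bound $Y^\alpha$ in~(b) leads to the exponent $15\alpha/(\alpha+1)$ there, and this
  is less than~$10$ exactly when $\alpha < 2$.
\end{Remark}

\section{Counting Abelian Surfaces}

By a theorem of Weil, in the form given in \cite[Theorem~3.1]{GGR}, a principally
polarised abelian surface over~$\Q$ is exactly one of the following, with its natural
polarisation: the Jacobian of a curve of genus~$2$ over~$\Q$, a product of two elliptic
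curves over~$\Q$, or the Weil restriction $\Res_{K/\Q} E$ of an elliptic curve over a
quadratic field. The decomposition of a principal polarisation is unique. So the
surface determines the unordered pair of factors in the second case, and it
determines $K$ and, up to conjugation, $E$ in the third.

\begin{Lemma} \label{L:products}
  The number of products $E_1 \times E_2$ of height at most~$X$ is
  $5\kappa^2 X^{10} \log X + O(X^{10})$.
\end{Lemma}
\begin{proof}
  We have $H(E_1 \times E_2) = H(E_1) H(E_2)$. Let $Y_0 > 0$ be the least height of
  an elliptic curve. By~\eqref{E:Hortsch}, the number of ordered pairs is
  \[ \sum_{H(E) \le X/Y_0} \Bigl(\kappa \frac{X^{10}}{H(E)^{10}}
        + O\Bigl(\frac{X^7}{H(E)^7}\Bigr)\Bigr)
       = 10 \kappa^2 X^{10} \log X + O(X^{10})\,, \]
  by partial summation. Only $O(X^5)$ pairs have $E_1 = E_2$.
\end{proof}

For the Weil restrictions we cannot afford to lose a logarithm, so the naive
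height is not sufficient.

\begin{Lemma} \label{L:Weil}
  For large~$X$, the number of Weil restrictions of height at most~$X$ is $\asymp X^{10}$.
\end{Lemma}
\begin{proof}
  Let $K$ be a quadratic field of discriminant~$d$, and let $E/K$ be an elliptic curve
  with a nonzero differential~$\omega$. Write the N\'eron lattice as $\fb\omega$.
  The usual invariants of $(E, \omega)$ satisfy $c_4 \in \fb^4$, $c_6 \in \fb^6$ and
  $\Delta \in \fb^{12}$. Put
  $H_K(E) = (\Nm\fb)^{-1} \prod_\sigma \|\omega\|_\sigma^{-1}$, where $\sigma$ runs over
  the two complex embeddings. N\'eron models commute with Weil restriction
  \cite[\S~7.6]{BLR}. Comparing the covolumes of their Lie algebras gives
  \[ H(\Res_{K/\Q} E) = |d|^{1/2} H_K(E)\,. \]

  Let $m_\sigma = \max\{|\sigma c_4|^{1/4}, |\sigma c_6|^{1/6}\}$. Let $y_\sigma$ be the
  imaginary part of the period ratio of~$E^\sigma$, taken in the standard fundamental
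  domain. On this domain, $\max\{|E_4|, |E_6|\} \asymp 1$ for the Eisenstein series. Hence
  \begin{equation} \label{E:elliptic}
    \|\omega\|_\sigma^2 \asymp y_\sigma m_\sigma^{-2}\,, \qquad
    |\sigma\Delta| \asymp e^{-2\pi y_\sigma} m_\sigma^{12}\,.
  \end{equation}

  We count the curves with $H_K(E) \le Y$. By scaling~$\omega$, we can take $\fb$ from a
  fixed set of representatives of the ideal classes, and we can reduce the ratio of the
  two~$m_\sigma$ modulo units. This leaves $\ll h_K (1 + R_K) \ll |d|$ cases, where $h_K$ and
  $R_K$ are the class number and the regulator. In each case $\fb$ is fixed and the ratio is
  fixed up to a factor~$2$.

  Fix such a case, an embedding~$\tau$ at which $y_\sigma$ is largest, and the integer
  $n \ge 0$ with $n \le y_\tau < n+1$. Put $Z = (n+1) Y$. By~\eqref{E:elliptic}, there are fixed
  numbers~$\rho_\sigma$ with $m_\sigma \le \rho_\sigma$ and
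  $\prod_\sigma \rho_\sigma \ll Z \Nm\fb$. If any curve exists, then
  $|\Nm\Delta| \ge (\Nm\fb)^{12}$ forces $Z^6 \gg e^{\pi n}$. By Lemma~\ref{L:box}, there are
  $\ll Z^4$ choices for~$c_4$. Since $c_4^3 - c_6^2 = 1728\Delta$, the number $\tau c_6$
  lies within $O(e^{-\pi n} \rho_\tau^6)$ of a square root of~$\tau c_4^3$. So there are
  $\ll 1 + e^{-\pi n} Z^6 \ll e^{-\pi n} Z^6$ choices for~$c_6$.

  Summing over~$n$, $\tau$ and the cases, we find $\ll |d|\,Y^{10}$ curves. The number of Weil
  restrictions is therefore $\ll \sum_d |d|\,(X |d|^{-1/2})^{10} \ll X^{10}$.

  For the lower bound, take $K = \Q(i)$ and the curves $y^2 = x^3 + ax + b$ with
  $a, b \in \Z[i]$, $|a| \le Z^2$ and $|b| \le Z^3$. By M\"obius inversion, $\gg Z^{10}$ of these
  pairs have nonzero discriminant and admit no prime~$\varpi$ with $\varpi^4 \mid a$ and
  $\varpi^6 \mid b$. Each isomorphism class arises from at most two such pairs.
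  For $\omega = dx/2y$ we have $\Nm\fb \ge 1$, so $H_K(E) \ll Z$ by~\eqref{E:elliptic}.
  Now take $Z$ to be a small multiple of~$X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
  Combine Lemmas \ref{L:products} and~\ref{L:Weil} with Theorem~\ref{T:curves}.
\end{proof}

\begin{Corollary}
  Order the principally polarised abelian surfaces over~$\Q$ by Faltings height.
  Then the products of elliptic curves have density~$1$. Among the remaining surfaces,
  the Weil restrictions have density~$1$.
\end{Corollary}

\end{document}
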